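\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\subjclass[2020]{42B25, 43A80, 53C17}
\keywords{Maximal functions, nilpotent Lie groups, dimension-free estimates}

\begin{document}

\title[Maximal functions on nilpotent groups]{Dimension-free maximal inequalities on nilpotent Lie groups and the size of the commutator subgroup}
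\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a simply connected nilpotent Lie group with any left-invariant Riemannian or sub-Riemannian metric. We prove that the $L^p$ norm, $p>1$, of the centered Hardy-Littlewood maximal operator is bounded in terms of $p$ and $m=\dim[\G,\G]$ alone. On Carnot groups the bound is polynomial in $m$, and a power of $m$ is necessary. Thus Stein's dimension-free theorem fails already in step two. We also show that the weak $(1,1)$ norm on Carnot groups can grow faster than the topological dimension.
\end{abstract}

\maketitle

\section{Introduction}

Stein \cite{S82} proved that the centered maximal operator over Euclidean balls is bounded on $L^p(\R^n)$, $p>1$, with a constant independent of $n$. Stein and Str\"omberg \cite{SS83} showed that its weak $(1,1)$ norm is $O(n)$; see \cite{SpSt26,W26} for recent improvements. Their more general $O(n\log n)$ estimate extends to metric spaces \cite{NT10}, and gives $O(Q\log Q)$ on a Carnot group of homogeneous dimension $Q$.

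The two Euclidean theorems have been carried over to several families of nilpotent groups. Zienkiewicz \cite{Z05} obtained dimension-free $L^p$ bounds on the Heisenberg groups with their standard distance. Weak $(1,1)$ bounds that are linear in the dimension were proved on Heisenberg groups in \cite{Li09} and on H-type groups in \cite{LQ14,BLZ25}. Bi and Li \cite{BL26} treated generalized H-type groups with a family of Riemannian and sub-Riemannian metrics. Under an assumption on multiplicities, they obtained the bound $O(C^mn)$, where $m$ is the dimension of the center. These weak type estimates rest on explicit formulas for the distance and the Poisson kernel. The companion question in \cite{BL26}, whether volume doubling is uniform in the metric, has since been answered in step two \cite{BZ26} and for all nilpotent groups \cite{EGS26}.

We ask how far the Euclidean maximal theorems extend to general nilpotent groups and general metrics. It turns out that the relevant parameter is the dimension $m$ of the commutator subgroup. For fixed $m$, Stein's theorem holds uniformly in the group and in the metric (Theorem \ref{thm-nil}). On Carnot groups the constant is at most a power of $m$ (Theorem \ref{thm-carnot}). On the other hand, it is at least a power of $m$ on suitable groups of step two, and in higher step even the linear weak $(1,1)$ bound fails (Theorem \ref{thm-lower}).

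The upper bounds use no formula for the distance and no heat kernel estimate. As in \cite{SS83,Z05}, we dominate ball averages by spherical ones. However, the slices of a ball can vary by a factor exponential in $m$ along a great sphere. We therefore use small spheres, along which the slices are almost constant. The lower bounds come from groups whose unit ball has most of its volume very close to two parallel hyperplanes, far from the center.

Section \ref{sec-set} contains the statements. Slices of balls are studied in Section \ref{sec-slice}, the upper bounds are proved in Section \ref{sec-upper}, and the lower bounds in Section \ref{sec-lower}.

\section{Settings and statement of results}\label{sec-set}

\subsection{Notation}
The letters $C,c$ denote positive absolute constants. We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Subscripts indicate dependence on parameters. We use $|\cdot|$ for Euclidean norms and for Lebesgue measure, and put $\hat x=x/|x|$. The orthogonal projection onto a subspace $E$ is $P_E$. Integrals over spheres are taken with respect to the uniform probability measure $\sigma$.

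\subsection{Groups and distances}
Let $\G$ be a connected, simply connected nilpotent Lie group. We identify it with its Lie algebra $\g$ by the exponential map and write $g\cdot g'$ for the product. Haar measure is then Lebesgue measure. Put
\[
\g'=[\g,\g],\qquad m=\dim\g'.
\]
We assume $m\ge1$, the case $m=0$ being Stein's theorem.

Let $V\subset\g$ be a generating subspace with a Euclidean norm. For $u\in L^2([0,1];V)$, let $\End(u)$ be the endpoint of the curve that starts at $0$ and has left logarithmic derivative $u$. The Carnot-Carath\'eodory distance from $0$ to $g$ is
\[
d(g)=\min\{\|u\|_2:\ \End(u)=g\}.
\]
Every left-invariant sub-Riemannian metric arises in this way, and the Riemannian ones correspond to $V=\g$. Set $B(r)=\{d<r\}$ and
\[
Mf(g)=\sup_{r>0}\fint_{B(r)}|f(g\cdot g')|\,dg'.
\]
We call $(\G,d)$ a \emph{Carnot group} if $V$ is the first layer of a stratification $\g=\bigoplus_jV_j$. Its homogeneous dimension is $Q=\sum_jj\dim V_j$.

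\subsection{Statement of the results}

\begin{theorem}\label{thm-nil}
For $1<p<\infty$ and $m\ge1$ there is a constant $C(p,m)$ such that
\[
\|M\|_{L^p\to L^p}\le C(p,m)
\]
for every simply connected nilpotent Lie group with $\dim\g'=m$ and every left-invariant Riemannian or sub-Riemannian metric on it.
\end{theorem}

\begin{corollary}
On the generalized H-type groups $\G(2n,m,\mathbb U,\mathbb W)$ of \cite{BL26}, the operators $M_{\mathbb B}$ are bounded on $L^p$, $p>1$, uniformly in $n,\mathbb U,\mathbb W,\mathbb B$, with no assumption on multiplicities. On Heisenberg groups, one constant $C_p$ works for all dimensions and all left-invariant Riemannian or sub-Riemannian metrics.
\end{corollary}

\begin{theorem}\label{thm-carnot}
Let $1<p<\infty$. On every Carnot group,
\[
\|M\|_{L^p\to L^p}\lesssim_p\big(m^7\log(2m)\big)^{1/p}.
\]
In step two, $m^7$ can be replaced by $m^2$.
\end{theorem}

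For the lower bounds we use two families of Carnot groups with $\dim\g'=m$. Brackets that are not listed vanish.
\begin{itemize}
\item The group $\mathbb T_m$ has step two and dimension $2m+1$. Its brackets are $[X,Y_i]=T_i$ for $1\le i\le m$, and $X,Y_1,\dots,Y_m$ is an orthonormal basis of $V$.
\item The filiform group $\mathbb L_m$ has dimension $m+2$. Its brackets are $[X,Y_{j-1}]=Y_j$ for $1\le j\le m$, and $X,Y_0$ is an orthonormal basis of $V$.
\end{itemize}

\begin{theorem}\label{thm-lower}
Let $1\le p<\infty$ and $m\ge2$. Then
\begin{align*}
\|M\|_{L^p\to L^{p,\infty}}&\gtrsim m^{1/(2p)}&&\text{on }\mathbb T_m,\\
\|M\|_{L^p\to L^{p,\infty}}&\gtrsim\big(m^{3/2}/\log^3m\big)^{1/p}&&\text{on }\mathbb L_m.
\end{align*}
In particular, for no finite $p$ is there a dimension-free bound on all step-two Carnot groups, and the weak $(1,1)$ norm on Carnot groups is not $O(\dim\G)$.
\end{theorem}

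\begin{remark}
The lower bounds also hold for suitable left-invariant Riemannian metrics. Indeed, $d$ is an increasing limit of such distances $d_i$, and its spheres are null sets by homogeneity. Hence $Mf\le\liminf_iM_{d_i}f$.
\end{remark}

\begin{remark}
The largest $L^p$ norm among Carnot groups with given $m$ thus lies between two powers of $m^{1/p}$. We do not determine the optimal power. For the general metrics of Theorem \ref{thm-nil}, our proof does not give a polynomial bound.
\end{remark}

\section{Uniform estimates for the slices of a ball}\label{sec-slice}

\subsection{A splitting of the Lie algebra}
Put
\begin{equation}\label{eq-W}
W=\{x\in V:\ [[x,\g],\g]=0,\ \ x\perp V\cap\g'\},\qquad N=\dim W.
\end{equation}
Let $V'$ be the orthogonal complement of $W$ in $V$, and let $\h=V'+\g'$. Then $\h$ is an ideal. Since $\g=V+\g'$ and $W\perp V\cap\g'$, we have $\g=W\oplus\h$. We write points of $\G$ as $(x,z)=x+z$ with $x\in W$ and $z\in\h$. For a step-two Carnot group, $V'=0$. In general,
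\begin{equation}\label{eq-dim}
\dim V'\le m^3.
\end{equation}
To see this, let $\mathfrak c$ be the centralizer of $\g'$. By Engel's theorem its codimension $l$ is at most $m(m-1)/2$. The Jacobi identity shows that $[\mathfrak c,\mathfrak c]$ is central. Hence $[x,\g]$ is central whenever $x\in\mathfrak c$ commutes with a fixed complement of $\mathfrak c$. These $x$ form a subspace of codimension at most $l(m+1)$ in $\g$, so $\dim V'\le l(m+1)+m\le m^3$.

For $y\in W$, the space $[y,\g]$ is central and $[y,\g']=0$. The Campbell-Hausdorff formula gives
\begin{equation}\label{eq-law}
g\cdot y=g+y+\tfrac12[g,y],\qquad y\cdot g\cdot y=g+2y,\qquad y\cdot g\cdot(-y)=g+[y,g].
\end{equation}
Moreover, for every control $u$,
\begin{equation}\label{eq-end}
\End(u+y)=\End(u)+y+[y,\mu(u)],\qquad \mu(u)=\int_0^1(s-\tfrac12)\,u(s)\,ds.
\end{equation}
Indeed, if $\gamma$ has control $u+y$, then $\gamma(s)\cdot(-sy)$ has logarithmic derivative $u+s[y,u]$. Thus $\gamma(1)=(\End(u)+[y,\int su])\cdot y$. Now use \eqref{eq-law} and $\End(u)\equiv\int u\pmod{\g'}$.

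\subsection{Stability of the excess}
If $\End(u)=(x,z)$, then $P_W\int u=x$. So the \emph{excess}
\[
\ell(x,z)=d(x,z)-|x|
\]
is nonnegative. Define
\[
\F(x,a)=\{z\in\h:\ \ell(x,z)<a\},\qquad F(x,a)=|\F(x,a)|.
\]
The slice of $B(r)$ over $x$ is $\F(x,r-|x|)$.

\begin{lemma}\label{lem-stab}
Let $x\in W\setminus\{0\}$, $v\in W$, $z\in\h$ and $0<\delta\le1$.

(i) $\ell((1+\delta)x,z)\le\ell(x-v,z)+C|v|^2/(\delta|x|)$.

(ii) If $|1-\lambda|\le3\delta$, then $\ell\big((1+\delta)x,\,z+[v,\lambda x+z]\big)\le\ell(x,z)+C|v|^2/(\delta|x|)$.

(iii) There is a subspace $K$ of $W\cap x^\perp$, of codimension at most $m$ and depending on $(x,z)$, such that $\ell(x+y,z)\le\ell(x,z)$ for all $y\in K$.
\end{lemma}

\begin{proof}
Let $x_1,v_1\in W$, $x_1\ne0$, and $|\beta|\le7$. By \eqref{eq-end}, the control $x_1+(1+12\beta(s-\frac12))v_1$ ends at $x_1+v_1+\beta[x_1,v_1]$. Its squared norm is $|x_1+v_1|^2+12\beta^2|v_1|^2$. Therefore
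\begin{equation}\label{eq-move}
d(x_1+v_1+\beta[x_1,v_1])\le|x_1|+\langle\hat x_1,v_1\rangle+C|v_1|^2/|x_1|.
\end{equation}
Take $x_1=\delta x/2$. By \eqref{eq-law},
\begin{align*}
((1+\delta)x,z)&=(x_1\cdot\tfrac v2)\cdot(x-v,z)\cdot(\tfrac v2\cdot x_1),\\
((1+\delta)x,z+[v,\lambda x+z])&=\big(x_1\cdot v+(1-\lambda)[x,v]\big)\cdot(x,z)\cdot\big((-v)\cdot x_1\big).
\end{align*}
Apply the triangle inequality and estimate the outer factors by \eqref{eq-move}. For (i), use also $|x-v|\le|x|-\langle\hat x,v\rangle+|v|^2/(2|x|)$. In both cases the terms linear in $v$ cancel, which gives (i) and (ii).

For (iii), let $u$ be a minimizing control for $(x,z)$, and let $K$ consist of the $y\in W\cap x^\perp$ with $[y,\mu(u)]=0$. For such $y$ the control $u+y$ ends at $(x+y,z)$. Hence
\[
\ell(x+y,z)\le\sqrt{d(x,z)^2+|y|^2}-\sqrt{|x|^2+|y|^2}\le\ell(x,z).\qedhere
\]
\end{proof}

Taking $v=0$ in (i), we obtain a monotonicity property that will be used without further mention:
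\[
\F(x,a)\subset\F(\lambda x,a')\qquad(\lambda\ge1,\ a'\ge a).
\]

\subsection{Volume of the slices}
For $x\in W$ and $\kappa>0$, put
\[
\K(x,\kappa)=\{h+[x,v]:\ h\in\h,\ d(h)\le\kappa,\ v\in V,\ |v|\le\kappa\}.
\]
This is a compact symmetric neighborhood of $0$ in $\h$. It increases with $\kappa$, and as $x$ moves outward along a ray. Also $\K(x,\kappa)\cdot\K(x,\kappa')\subset\K(x,\kappa+\kappa')$.

\begin{lemma}\label{lem-box}
If $\kappa^2=a(2|x|+a)$, then $\K(x,c\kappa)\subset\F(x,a)\subset\K(x,\kappa)$.
\end{lemma}

\begin{proof}
The condition $z\in\F(x,a)$ means $d(x,z)^2<|x|^2+\kappa^2$. Write a control for $(x,z)$ as $x+w$. By \eqref{eq-end}, the condition is equivalent to
\[
z=\End(w)+[x,\mu(w)]\quad\text{for some $w$ with } P_W\textstyle\int w=0,\ \ \|w\|_2<\kappa .
\]
Since $|\mu(w)|\le\|w\|_2$, the second inclusion follows.

Conversely, given $h\in\h$ and $v\in V$, let $w_1$ be a control supported in $[0,\frac12]$ with endpoint $h$ and norm $\sqrt2\,d(h)$. Fix a bounded function $\phi$ supported in $[\frac12,1]$ with $\int\phi=0$ and $\int s\phi=1$. Then $w=w_1+\phi\,(v-\mu(w_1))$ satisfies $\End(w)=h$, $\mu(w)=v$ and $\|w\|_2\lesssim d(h)+|v|$.
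\end{proof}

The next proof lifts $\G$ to a Carnot group. Lifting is also the method behind the uniform doubling theorem of \cite{EGS26}.

\begin{lemma}\label{lem-growth}
There are $q\ge2$ and $D\ge1$, bounded in terms of $m$, such that for $\lambda\ge1$
\begin{equation}\label{eq-growth}
F(\lambda x,\lambda a)\le D\lambda^qF(x,a),\qquad|\K(\lambda x,\lambda\kappa)|\le D\lambda^q|\K(x,\kappa)|.
\end{equation}
On a Carnot group these are equalities for all $\lambda>0$, with $D=1$ and $q=Q-N\le3m^3$. On a step-two Carnot group, $q=2m$.
\end{lemma}

\begin{proof}
On a Carnot group the dilations preserve $W$ and $\h$, and have Jacobian $\lambda^{Q-N}$ on $\h$. The step is at most $m+1$, so $Q-N\le m^3+m(m+1)$ by \eqref{eq-dim}.

In general, put $V^1=V$ and $V^{j+1}=[V,V^j]$. Then $\tilde\g=\bigoplus_jV^j\mathsf t^j$ is a stratified subalgebra of the polynomial algebra $\g[\mathsf t]$, with first layer $V\mathsf t\cong V$. The subspace $W\mathsf t$ has the two properties in \eqref{eq-W}. Use it to define $\tilde\h=V'\mathsf t+[\tilde\g,\tilde\g]$ and the sets $\tilde\K(x,\kappa)$. Their volume is homogeneous of degree
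\[
q=\dim V'+\sum_{j\ge2}j\dim V^j\lesssim_m1.
\]
Choose a maximal family of disjoint translates $z_i\cdot\tilde\K(x/2,\kappa/2)$ with $z_i\in\tilde\K(\lambda x,\lambda\kappa)$. They lie in $\tilde\K(2\lambda x,2\lambda\kappa)$, so there are at most $(4\lambda)^q$ of them. By maximality, the sets $z_i\cdot\tilde\K(x,\kappa)$ cover $\tilde\K(\lambda x,\lambda\kappa)$.

Evaluation at $\mathsf t=1$ is a homomorphism. It maps $\tilde\K(x,\kappa)$ onto $\K(x,\kappa)$, because both groups have the same controls. Hence $|\K(\lambda x,\lambda\kappa)|\le(4\lambda)^q|\K(x,\kappa)|$. The estimate for $F$ follows from Lemma \ref{lem-box}.
\end{proof}

Integrating over $x$, we get
\begin{equation}\label{eq-vol}
|B(\lambda r)|\le D\lambda^{N+q}|B(r)|,\qquad\lambda\ge1.
\end{equation}

Let $\mathbb S$ be the unit sphere of $W$. The following reverse H\"older inequality is needed only when $d$ is not homogeneous.

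\begin{lemma}\label{lem-RH}
For $N\ge1$, $r>0$ and $1<\nu<\infty$,
\[
\Big(\int_{\mathbb S}F(r\omega,r/N)^\nu\,d\sigma(\omega)\Big)^{1/\nu}\lesssim_{m,\nu}\int_{\mathbb S}F(r\omega,r/N)\,d\sigma(\omega).
\]
\end{lemma}

\begin{proof}
Put $\kappa=r/\sqrt N$ and $\Psi(\xi)=|\K(\kappa\xi,\kappa)|$ for $\xi\in W$. By Lemmas \ref{lem-box} and \ref{lem-growth},
\[
\mathbf 1_{\{|\xi|\ge\sqrt N\}}F(r\hat\xi,r/N)\lesssim_m\Psi(\xi)\lesssim_m(1+|\xi|/\sqrt N)^qF(r\hat\xi,r/N).
\]
It is therefore enough to prove $\|\Psi\|_\nu\lesssim_{m,\nu}\|\Psi\|_1$ for the standard Gaussian measure on $W$. These norms are finite.

Fix $\xi$ and $z=h+[\kappa\xi,v]\in\K(\kappa\xi,\kappa)$. Let $\zeta$ be a standard Gaussian vector and $\xi'=(\xi+\zeta)/\sqrt2$. Let $P$ project $W$ onto the orthogonal complement of $\{y\in W:[y,v]=0\}$. Its rank is at most $m$, so $|P\zeta|^2\le2m$ with probability at least $1/2$. We have
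\[
z=h-[\kappa P\zeta,v]+[\kappa\xi',\sqrt2\,v].
\]
For $y\in W$, the central element $[y,v]$ is the group commutator of $y$ and $v$, so $d([y,v])\le2|y|+2|v|$. Thus $z\in\K(\kappa\xi',C\sqrt m\,\kappa)$ with probability at least $1/2$.

Integration in $z$ and \eqref{eq-growth} give $\Psi(\xi)\lesssim_m\E\,\Psi((\xi+\zeta)/\sqrt2)$. By Nelson's hypercontractivity theorem \cite{N73}, the operator on the right is a contraction from $L^{(\nu+1)/2}$ to $L^\nu$. Hence
\[
\|\Psi\|_\nu\lesssim_m\|\Psi\|_{(\nu+1)/2}\le\|\Psi\|_1^{\theta}\|\Psi\|_\nu^{1-\theta}
\]
with $\theta=\theta(\nu)>0$, and the lemma follows.
\end{proof}

\section{Proof of Theorems \ref{thm-nil} and \ref{thm-carnot}}\label{sec-upper}

It suffices to consider continuous $f\ge0$ with compact support. Fix an integer $k=k(p)\ge3$ with $k/(k-1)<p$, and set
\begin{equation}\label{eq-par}
b=m(1+\dim V'),\quad\delta=\frac1q,\quad\eps=\frac{c_0\delta}{kb},\quad\Lambda=(1+\delta)^3,\quad r_j=(1+\eps)^j\ \ (j\in\mathbb Z).
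\end{equation}
Here $c_0$ is a sufficiently small absolute constant.

\subsection{Auxiliary maximal functions}

The first lemma is the maximal inequality for tempered sequences, due to Lindenstrauss \cite{L01}; see also \cite{SS83,NT10}. We include a proof.

\begin{lemma}\label{lem-cover}
Let $\Omega_j,\Omega_j^+$ be bounded sets of positive measure in a nilpotent Lie group. Suppose that $\Omega_j\cdot\Omega_i^{-1}\subset\Omega_j^+$ for $i<j$, and that $|\Omega_j^+|\le A|\Omega_j|$. Then $f\mapsto\sup_j\fint_{g\cdot\Omega_j}|f|$ has weak $(1,1)$ norm at most $2(1+A)$.
\end{lemma}

\begin{proof}
We may take finitely many indices. Let $T_jf(g)$ and $T_j^+f(g)$ be the integrals of $f$ over $g\cdot\Omega_j$ and $g\cdot\Omega_j^+$, both divided by $|\Omega_j|$. Starting from the largest index, let $\chi_j$ be the indicator of
\[
\{T_jf>1\}\cap\Big\{\sum_{i>j}(T_i^+)^*\chi_i<1\Big\}.
\]
Then $|\{\sup_jT_jf>1\}|\le(1+A)\sum_j\int\chi_j\le(1+A)\int f\sum_jT_j^*\chi_j$.

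Fix $g$, and let $j$ be the smallest index with $T_j^*\chi_j(g)>0$, if there is one. There is $g'$ with $\chi_j(g')=1$ and $g\in g'\cdot\Omega_j$. For $i>j$, the hypothesis gives $T_i^*\chi_i(g)\le(T_i^+)^*\chi_i(g')$. Hence $\sum_iT_i^*\chi_i(g)\le2$.
\end{proof}

This settles the case of small $N$. Put $L=N+q$, and divide the balls of radii $(1+1/L)^j$ into $O(L\log L)$ sequences whose consecutive radii have ratio at least $L$. By \eqref{eq-vol} and Lemma \ref{lem-cover}, the weak $(1,1)$ norm of $M$ is $O(D^2L\log L)$. If $N<q+k$, both theorems follow by interpolation with $L^\infty$. \emph{From now on, $N\ge q+k$.}

\begin{lemma}\label{lem-ray}
Let $\omega\in\mathbb S$ and $\rho_0,a_0>0$. Put $\rho_j=\rho_0r_j$, $a_j=a_0r_j$ and
\[
\Omega_j=\{(s\omega,z):\ (1-\eps)\rho_j\le s\le\rho_j,\ \ z\in\F(\Lambda\rho_j\omega,a_j)\}.
\]
The operator $\mathcal Nf(g)=\sup_j\fint_{\Omega_j}|f(g\cdot(s\omega,z))|\,ds\,dz$ satisfies
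\[
\|\mathcal N\|_{L^p(\G)\to L^p(\G)}\lesssim_p\big(D\eps^{-1}\log\eps^{-1}\big)^{1/p}.
\]
\end{lemma}

\begin{proof}
The operator acts separately on the left cosets of the subgroup $\R\omega+\h$, so we work in that subgroup. Write $x_j=\Lambda\rho_j\omega$. We claim that if $r_i\le\eps^2r_j$, then $\Omega_j\cdot\Omega_i^{-1}$ is contained in
\[
\Omega_j^+=\{(s\omega,z):\ (1-2\eps)\rho_j\le s\le\rho_j,\ \ z\in\F((1+2\delta)x_j,(1+2\delta)a_j)\}.
\]
By \eqref{eq-growth}, $|\Omega_j^+|\le2e^2D|\Omega_j|$. Granting the claim, we apply Lemma \ref{lem-cover} to $O(\eps^{-1}\log\eps^{-1})$ subsequences and interpolate with $L^\infty$.

Let $g=(s\omega,z)\in\Omega_j$ and $g'=(s'\omega,z')\in\Omega_i^{-1}$. The required bounds on $s+s'$ are clear. Put $y=(x_j-s\omega)/2$. By \eqref{eq-law}, $g\cdot g'$ has the same $\h$-component as
\begin{equation}\label{eq-three}
(y+\delta x_j)\cdot g\cdot g'\cdot(y+\delta x_j)=(\delta x_j)\cdot(x_j,z)\cdot(x'',z''),
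\end{equation}
where
\[
(x'',z'')=(-y)\cdot g'\cdot y\cdot(\delta x_j)=\big(s'\omega+\delta x_j,\ z'+\beta[x_j,z']\big),\qquad|\beta|\le1.
\]
The vector $x''$ is a positive multiple of $\omega$, and $\delta|x_j|/2\le|x''|\le\delta|x_j|$.

By Lemma \ref{lem-box}, $z'\in\K(x_i,\kappa_i)$ with $\kappa_i^2=a_i(2|x_i|+a_i)$. In particular, $z'$ is congruent modulo $\g'$ to a vector of $V$ of length at most $\kappa_i$. Hence $z''\in\K(x'',4\kappa_i/\delta)$. On the other hand,
\[
(4\kappa_i/\delta)^2\le16\eps^4\delta^{-2}a_j(2|x_j|+a_j)\le32c_0^4\;\delta a_j\,(2|x''|+\delta a_j).
\]
For small $c_0$, Lemma \ref{lem-box} gives $\ell(x'',z'')<\delta a_j$. The $W$-components of the three factors in \eqref{eq-three} point in the same direction. So their product has excess less than $(1+\delta)a_j$, and the claim follows.
\end{proof}

For a $k$-dimensional subspace $E\subset W$, define
\[
S_Ef(g)=\sup_{t>0}\int_{\mathbb S\cap E}|f(g\cdot t\xi)|\,d\sigma(\xi).
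\]
Ryu and Seeger \cite{RS24} proved that on any step-two group with first layer $\R^k$, $k\ge3$, the maximal operator over the spheres of the first layer is bounded on $L^p$ for $p>k/(k-1)$. We use this only for the free step-two group of rank $k$. An isometry $\R^k\to E$ extends to a homomorphism of that group into $\G$, which then acts on $\G$ by right translations. Transference for amenable groups \cite{CW77} gives
\begin{equation}\label{eq-sph}
\|S_Ef\|_p\lesssim_p\|f\|_p,
\end{equation}
uniformly in $\G$ and $E$.

\subsection{Decomposition into small spheres}

Choose $\omega\in\mathbb S$ uniformly, then a uniformly random $k$-dimensional subspace $E\subset W\cap\omega^\perp$, and then $\xi\in\mathbb S\cap E$ uniformly. Let $\Pi_\omega$ project $W$ onto the orthogonal complement of
\[
\{y\in W:\ [y,\omega]=0,\ \ [y,\h]=0\}.
\]
Since $[W,\g']=0$, its rank is at most $b$. Put
\[
\vartheta=\frac{N-1}{4kb}\,\|\Pi_\omega P_E\|_{\mathrm{HS}}^2,\qquad\tau=\frac{1+\vartheta/2}N.
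\]
Let $\gamma$ be a standard Gaussian vector in $W\cap\omega^\perp$. Apply Jensen's inequality over an orthonormal basis of $E$, and then over $|\gamma|^2$. This gives
\begin{equation}\label{eq-theta}
\E[e^\vartheta\mid\omega]\le\E\,e^{|\Pi_\omega\gamma|^2/(4b)}\le\Big(1-\frac1{2b}\Big)^{-b/2}\le2.
\end{equation}

For $0<\alpha<1$, let $\mathcal N_{\alpha,\omega,E}$ be the operator of Lemma \ref{lem-ray} with $\rho_0=1-\alpha$ and $a_0=\Lambda(\alpha+\tau)$. Write
\[
\F_j=\F\big(\Lambda(1-\alpha)r_j\omega,\ \Lambda(\alpha+\tau)r_j\big)
\]
for the corresponding slices. In the next proposition the right-hand side does not depend on $r$, and the interval $[r_j,r_{j+1}]$ does not depend on $N$.

\begin{prop}\label{prop-dom}
Let $r_j\le r\le r_{j+1}$, $0<\alpha<1$ and $\rho=(1-\alpha)r$. Then
\[
\int_{\mathbb S}\int_{\F(\rho\omega_0,\alpha r)}f(g\cdot(\rho\omega_0,z))\,dz\,d\sigma(\omega_0)\le2\,\E\big[\,|\F_j|\ \mathcal N_{\alpha,\omega,E}(S_Ef)(g)\big].
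\]
\end{prop}

\begin{proof}
Put $\rho_j=(1-\alpha)r_j$. Fix $s\in[(1-\eps)\rho_j,\rho_j)$ and let $t=\sqrt{\rho^2-s^2}$, so that $t^2\le4\eps\rho_j^2$. Define
\[
x=s\omega+t\xi,\qquad\zeta=(t\omega-s\xi)/\rho.
\]
Like $(\omega,\xi)$, the pair $(x/\rho,\zeta)$ is a uniformly random orthonormal pair. Moreover,
\[
x+y=\frac{\rho^2}s\,\omega,\qquad\text{where }\ y=\frac{\rho t}s\,\zeta,\quad|y|^2\lesssim\eps\rho_j^2,\quad\rho_j\le\frac{\rho^2}s\le(1+\delta)\rho_j.
\]

\textbf{Step 1: moving the slice from $x$ to the ray through $\omega$.}
Condition on $x$, and fix $z\in\F(x,\alpha r)$. Let $K$ be given by Lemma \ref{lem-stab} (iii), and put $v=y-P_Ky$. The vector $y$ is uniform on a sphere of $W\cap x^\perp$. So, with probability at least $1/2$,
\[
|v|^2\le2m|y|^2/(N-1).
\]
On this event, Lemma \ref{lem-stab} (i) and (iii), together with \eqref{eq-par}, give
\[
\ell((1+\delta)(x+y),z)\le\ell(x+P_Ky,z)+\frac{C\eps m\rho_j}{\delta N}<\alpha r+\frac{r_j}N.
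\]
Thus $z$ belongs to $\F^\omega:=\F((1+\delta)^2\rho_j\omega,\alpha r+r_j/N)$ with conditional probability at least $1/2$. Consequently the integral in the statement is at most
\begin{equation}\label{eq-step1}
2\,\E\int_{\F^\omega}f(g\cdot(s\omega+t\xi,z))\,dz.
\end{equation}

\textbf{Step 2: separating the spherical variable.}
By \eqref{eq-law} and the definition of $\Pi_\omega$,
\[
(s\omega+t\xi,z)=(s\omega,\tilde z)\cdot t\xi,\qquad\tilde z=z+[v',s\omega+z],\qquad v'=\tfrac t2\,\Pi_\omega\xi.
\]
The map $z\mapsto\tilde z$ is affine with unipotent linear part, so it preserves measure. Also $|v'|^2\lesssim\eps kb\,\vartheta\rho_j^2/N$.

Apply Lemma \ref{lem-stab} (ii) at the vector $(1+\delta)^2\rho_j\omega$, with $\lambda=s/((1+\delta)^2\rho_j)\in[1-3\delta,1]$. For $z\in\F^\omega$ and small $c_0$, we obtain
\[
\ell(\Lambda\rho_j\omega,\tilde z)<\alpha r+\frac{r_j}N+\frac{C\eps kb\,\vartheta\rho_j}{\delta N}\le\Lambda(\alpha+\tau)r_j.
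\]
That is, $\tilde z\in\F_j$. This set does not depend on $\xi$ or $s$. Changing variables and integrating in $\xi$, we bound \eqref{eq-step1} by
\[
2\,\E\int_{\F_j}S_Ef(g\cdot(s\omega,\tilde z))\,d\tilde z.
\]
Averaging over $s$ finishes the proof.
\end{proof}

\subsection{End of the proofs}
In polar coordinates on $W$, $|B(r)|$ equals $r^NZ(r)$ times the area of $\mathbb S$, where
\[
Z(r)=\int_0^1(1-\alpha)^{N-1}\int_{\mathbb S}F((1-\alpha)r\omega,\alpha r)\,d\sigma(\omega)\,d\alpha.
\]
The function $Z$ is nondecreasing. So Proposition \ref{prop-dom} yields
\begin{equation}\label{eq-main}
Mf\le\sup_j\frac2{Z(r_j)}\int_0^1(1-\alpha)^{N-1}\,\E\big[\,|\F_j|\ \mathcal N_{\alpha,\omega,E}(S_Ef)\big]\,d\alpha.
\end{equation}
By Lemma \ref{lem-ray} and \eqref{eq-sph}, we have uniformly in $\alpha,\omega,E$
\begin{equation}\label{eq-NS}
\|\mathcal N_{\alpha,\omega,E}(S_Ef)\|_p\lesssim_p\big(Dqb\log(qb)\big)^{1/p}\|f\|_p.
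\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-carnot}]
By homogeneity,
\[
\frac{|\F_j|}{Z(r_j)}=\frac{\Lambda^qF((1-\alpha)\omega,\alpha+\tau)}{Z(1)}
\]
does not depend on $j$, and $\Lambda^q\le e^3$. Enlarging the range of integration and rescaling, we find
\[
\int_0^1\rho^{N-1}F(\rho\omega,1+\tau-\rho)\,d\rho\le(1+\tau)^{N+q}\int_0^1\rho^{N-1}F(\rho\omega,1-\rho)\,d\rho.
\]
Since $N\ge q$, we have $(1+\tau)^{N+q}\le e^{2+\vartheta}$. By \eqref{eq-theta}, the weights in \eqref{eq-main} have total mass $O(1)$. Minkowski's inequality and \eqref{eq-NS} now give
\[
\|M\|_{L^p\to L^p}\lesssim_p\big(qb\log(qb)\big)^{1/p}.
\]
Finally, $qb\le6m^7$ in general, and $qb=2m^2$ in step two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nil}]
By \eqref{eq-growth} and $N\tau\ge1$,
\[
|\F_j|\lesssim_m(N\alpha+N\tau)^qF(r_j\omega,r_j/N).
\]
Restricting the integral defining $Z$ to $1/N\le\alpha\le2/N$, we also have
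\[
Z(r_j)\gtrsim_m\frac1N\int_{\mathbb S}F(r_j\omega,r_j/N)\,d\sigma(\omega).
\]
Let $w_j$ be the probability density on $\mathbb S$ proportional to $F(r_j\omega,r_j/N)$, and set
\[
\mathcal G_\omega f=\int_0^1N(1-\alpha)^{N-1}\,\E\big[(N\alpha+N\tau)^q\,\mathcal N_{\alpha,\omega,E}(S_Ef)\,\big|\,\omega\big]\,d\alpha.
\]
By \eqref{eq-theta} and \eqref{eq-NS}, $\|\mathcal G_\omega f\|_p\lesssim_{p,m}\|f\|_p$ for every $\omega$. By \eqref{eq-main}, H\"older's inequality and Lemma \ref{lem-RH} with $\nu=p/(p-1)$,
\[
Mf\lesssim_m\sup_j\int_{\mathbb S}w_j(\omega)\,\mathcal G_\omega f\,d\sigma(\omega)\lesssim_{p,m}\Big(\int_{\mathbb S}(\mathcal G_\omega f)^p\,d\sigma(\omega)\Big)^{1/p}.
\]
Taking the $L^p$ norm proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm-lower}}\label{sec-lower}

The norms in question are at least $1$, so we may assume that $m$ is large.

\subsection{Reduction to a concentration estimate}
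In both examples, the basis vectors other than $X$ span an abelian ideal. Write $g=a\cdot xX$, with $a$ in this ideal and $x\in\R$. Haar measure is $da\,dx$, and $g\mapsto x$ is a homomorphism.

\begin{lemma}\label{lem-red}
Suppose that $\big||x|-x_*\big|\le\eta$ on at least half of $B(1)$, where $x_*\ge1/2$. Then $\|M\|_{L^p\to L^{p,\infty}}\ge\frac14(4\eta)^{-1/p}$.
\end{lemma}

\begin{proof}
Since $B(1)$ is symmetric, $|x-x_*|\le\eta$ on at least a quarter of it. Let $g_0=a_0\cdot x_0X$ with $-x_*/\eta<x_0<0$, and take $r=|x_0|/x_*$. By dilation, $|x|\le r\eta\le1$ on at least a quarter of $g_0\cdot B(r)$.

On this ball, $|a-a_0|\le R_0$ for some $R_0$ that does not depend on $g_0$. Let $f$ be the indicator of $\{|x|\le1,\ |a|\le R+R_0\}$. Then $Mf\ge1/4$ on $\{-x_*/\eta<x<0,\ |a|\le R\}$. Now let $R\to\infty$.
\end{proof}

\subsection{The groups $\mathbb T_m$}
Here $a=(y,t)\in\R^m\times\R^m$. Let $\xi(s)$ be the $x$-coordinate of a horizontal curve, and let $v(s)\in\R^m$ be its control along the $Y_i$. The curve ends at
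\[
x=\xi(1),\qquad y=\int_0^1v,\qquad t=\int_0^1\xi v.
\]
Let $\bar\xi$ and $\varsigma^2$ be the mean and variance of $\xi$ on $[0,1]$. For a given nonconstant $\xi$, the least value of $\|v\|_2^2$ is $|y|^2+|t-\bar\xi y|^2/\varsigma^2$.

Write $t=\theta y+t^\perp$ with $t^\perp\perp y$, and put $Y=|y|$ and $T=|t^\perp|$. Both are positive almost everywhere. In the variables $(x,\theta,Y,T)$, Haar measure has density proportional to $Y^mT^{m-2}$.

Expand $\xi(s)=\bar\xi-\sqrt2\sum_{i\ge1}c_i\cos(i\pi s)$. Since $\xi(0)=0$,
\[
\bar\xi=\sqrt2\sum_ic_i,\quad x=2\sqrt2\sum_{i\text{ odd}}c_i,\quad\varsigma^2=\sum_ic_i^2,\quad\|\dot\xi\|_2^2=\pi^2\sum_ii^2c_i^2.
\]
Completing a square, we get $d^2=Y^2+2\pi T+\mathcal R$, where
\[
\mathcal R=\inf_\xi\Big\{\Big(\pi\varsigma-\frac T\varsigma\Big)^2+\pi^2\sum_{i\ge2}(i^2-1)c_i^2+\frac{(\theta-\bar\xi)^2Y^2}{\varsigma^2}\Big\}.
\]
Thus $B(1)=\{\mathcal R<u\}$ with $u=1-Y^2-2\pi T$.

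Put $\varsigma_0=\sqrt{T/\pi}$. If the expression in braces is less than $u$, then $|\varsigma-\varsigma_0|\le\sqrt u$ and $\sum_{i\ge2}|c_i|\lesssim\sqrt u$. Hence $\big||c_1|-\varsigma_0\big|\lesssim\sqrt u$, and on $B(1)$ we have
\begin{equation}\label{eq-star}
\big||x|-2\sqrt2\,\varsigma_0\big|\lesssim\sqrt u,\qquad|\theta-x/2|\lesssim\sqrt u/Y.
\end{equation}
Conversely, the path $\xi(s)=x(1-\cos\pi s)/2$ shows that $\mathcal R<u$ whenever
\[
0\le x-2\sqrt2\,\varsigma_0\le c\sqrt u\qquad\text{and}\qquad|\theta-x/2|\le c\,\varsigma_0\sqrt u/Y.
\]
For fixed $(Y,T)$, the admissible set of $(x,\theta)$ therefore has area between $cu\sqrt T/Y$ and $Cu/Y$.

Let $\mathcal D$ be the Dirichlet distribution with parameters $(m/2,\,m-1,\,2)$ for the triple $(Y^2,2\pi T,u)$. It corresponds to the density $Y^{m-1}T^{m-2}u$ in $(Y,T)$. Its moments satisfy
\[
\E_{\mathcal D}\,u\lesssim\frac1m,\qquad\E_{\mathcal D}\Big(2\pi T-\frac23\Big)^2\lesssim\frac1m,\qquad\E_{\mathcal D}\sqrt T\gtrsim1.
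\]
By the area bounds and the last inequality, the law of this triple under the uniform measure on $B(1)$ is at most $C\mathcal D$. Together with \eqref{eq-star}, this gives
\[
\fint_{B(1)}(|x|-x_*)^2\lesssim\frac1m,\qquad x_*=\frac1\pi\sqrt{\frac83}>\frac12.
\]
Lemma \ref{lem-red} applies with $\eta=C/\sqrt m$, which proves the first assertion.

\subsection{The groups $\mathbb L_m$}
Put $n=m+1$. A horizontal curve with $x$-coordinate $\xi$ and control $v$ along $Y_0$ ends at $a=\sum_j(\int\xi^jv)\,Y_j/j!$. We identify $a$ with the functional
\[
a(P)=\int_0^1P(\xi(s))\,v(s)\,ds
\]
on the polynomials of degree less than $n$. For an interval $J$, let $\mathcal E_J$ be the unit ball of the norm dual to $L^2(J)$. By translation and scaling, $|\mathcal E_J|=e_n|J|^{n^2/2}$, where $e_n$ depends only on $n$. Set $t=\sqrt{2/n}$.

\medskip
\textbf{Lower bound for the volume.}
Use curves for which $\xi$ increases from $0$ to $x\in(0,1)$, together with $\sqrt{1+w^2}\le1+w^2/2$. They show that the slice of $B(1)$ over $x$ contains the interior of $\sqrt{2(1-x)}\,\mathcal E_{[0,x]}$. Integrating over $1/n\le1-x\le1/n+1/n^2$, we obtain
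\begin{equation}\label{eq-fil-low}
|B(1)|\gtrsim n^{-2}e_n\,t^ne^{-n/2}.
\end{equation}

\textbf{Polynomial estimates.}
Let $1/2\le|J|\le2$ and $\|P\|_{L^2(J)}=1$. The classical bounds for Legendre polynomials \cite[Chapter VII]{Sz75} and Markov's inequality give
\begin{equation}\label{eq-poly}
\sup_J|P^{(i)}|\lesssim n(4n^2)^i\quad(i\ge0),\qquad P(\zeta)^2\lesssim\frac n{\sqrt{\operatorname{dist}(\zeta,\partial J)}}\quad(\zeta\in J).
\end{equation}
Let $J^\circ$ be the set of points of $J$ at distance at least $n^{-2}\log^4n$ from $\partial J$.

Choose $P$ uniformly on the unit sphere. By the second bound in \eqref{eq-poly}, $P(\zeta)$ is subgaussian with variance parameter $C\operatorname{dist}(\zeta,\partial J)^{-1/2}$. Integrating the fourth moment, and taking a union bound over a grid of mesh $n^{-4}$, we find
\begin{equation}\label{eq-random}
\E\int_{J^\circ}P^4\lesssim\log n,\qquad\mathbb P\Big(t\sup_{J^\circ}|P|>\frac12\Big)\lesssim n^4e^{-c\log^2n}.
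\end{equation}

\textbf{Upper bound for the slices.}
Fix $x$, and consider a curve of length less than $1$ ending at $a\cdot xX$. Let $J_0$ be the range of $\xi$, and let $J\supset J_0$ be the smallest interval with endpoints in $n^{-2}\mathbb Z$. There are $O(n^4)$ possible intervals $J$, and we treat each separately.

If $|J|<1/2$, enlarge it to an interval $J'$ of length $1/2$. By \eqref{eq-poly}, $a\in Cn\,\mathcal E_{J'}$. This set has volume $e_n(Cn)^n2^{-n^2/2}$, which is at most $e^{-cn^2}|B(1)|$ by \eqref{eq-fil-low}.

Now let $|J|\ge1/2$. Split $a=a'+a''$, where $a'$ is the part of the integral on which $\xi(s)\in J^\circ$. Expand $P$ at the two endpoints of $J$ to order $\lceil C\log^4n\rceil$. By \eqref{eq-poly}, $a''$ has norm at most $Cn$ and lies within $n^{-3}$ of a fixed subspace of dimension $O(\log^4n)$. So all possible $a''$ are covered by $e^{C\log^5n}$ translates of $n^{-2}\mathcal E_J$.

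To estimate $a'$, let $\|P\|_{L^2(J)}=1$, and suppose that $\phi=tP\mathbf 1_{J^\circ}$ satisfies $|\phi|\le1/2$. By the Cauchy-Schwarz inequality,
\[
\phi(\xi)\,v+\sqrt{1-\phi(\xi)^2}\,|\dot\xi|\le\sqrt{v^2+\dot\xi^2}.
\]
The path $\xi$ covers $J_0$, and its total variation is at least $2|J_0|-|x|$. Integrating, we get
\begin{equation}\label{eq-calib}
t\,a'(P)\le1-\int_{J_0}\sqrt{1-\phi^2}-\tfrac12(|J_0|-|x|).
\end{equation}
Put
\[
u_0=n(1-|x|),\qquad u=n(1-|J|)\le u_0,\qquad u'=u-\tfrac12(u_0-u).
\]
Since $2|J_0|-|x|<1$, we have $u'\ge-3/n$. Using $1-\sqrt{1-\phi^2}\le\phi^2/2+\phi^4$ in \eqref{eq-calib}, we obtain
\[
\frac{a'(P)}t\le\frac{1+u'}2+\frac Cn\Big(1+\int_{J^\circ}P^4\Big).
\]
For the remaining unit vectors $P$ we use $|a'(P)|\lesssim n$. By \eqref{eq-random}, the support function of the set of possible $a'$ has spherical mean at most
\[
t\Big(\frac{1+u'}2+\frac{C\log n}n\Big).
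\]
The same bound holds, with a larger $C$, after adding $n^{-2}\mathcal E_J$ to this set.

Urysohn's inequality \cite[Chapter 1]{P89} states that a bounded set has volume at most that of the ball whose radius is the spherical mean of its support function. Since $|J|^{n^2/2}\le e^{-nu/2}$, the part of the slice associated with $J$ has volume at most
\[
e^{C\log^5n}\,e_n\,t^n\Big(\frac{1+u'}2\,e^{-u/2}\Big)^n.
\]
Let $w=(u'-1)/2$. Then $u_0-1=2w+3(u-u')$ and $u\ge u'$, so
\[
\frac{1+u'}2\,e^{-u/2}=e^{-1/2}(1+w)e^{-w}e^{-(u-u')/2}\le e^{-1/2}e^{-c\min\{(u_0-1)^2,1\}}.
\]

Sum over $J$ and divide by \eqref{eq-fil-low}. The density of $x$ under the uniform measure on $B(1)$ is then at most
\[
\exp\big(C\log^5n-cn\min\{(u_0-1)^2,1\}\big).
\]
This tends to $0$ uniformly on the set where $|u_0-1|\ge n^{-1/2}\log^3n$. Hence Lemma \ref{lem-red} applies with $x_*=1-1/n$ and $\eta=n^{-3/2}\log^3n$. This proves the second assertion of Theorem \ref{thm-lower}. \qed

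\end{document}
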